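\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbf E}
\newcommand{\M}{\mathbf M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\f}{\boldsymbol f}
\newcommand{\p}{\mathfrak p}
\newcommand{\val}{\operatorname{val}}

\title[Joint measures for values of $E$- and $M$-functions]{Joint algebraic independence measures for values of $E$-functions and $M$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Liouville-type inequality for polynomials that involve, at the same time, values of Siegel $E$-functions and values of Mahler $M$-functions at algebraic points. When the $M$-functions share their base and their point of evaluation, the exponent has the optimal order of growth in the degree. For instance, the sum of $e$ and of any automatic number is an $S$-number. The main step is a quantitative form of the linear disjointness of the two rings of values.
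\end{abstract}

\maketitle

\section{Introduction}

The transcendence theories of Siegel $E$-functions and of Mahler $M$-functions lead to very similar theorems, but each of these theorems concerns only one of the two classes. This paper is about polynomials in which values of both kinds occur.

Let $\E$ be the ring of values of $E$-functions at algebraic points. Given an integer $q\geq2$ and $\alpha\in\Q$ with $0<|\alpha|<1$, let $\M_{q,\alpha}$ be the ring of values at $\alpha$ of the $M_q$-functions defined at this point. Let $\M$ be the ring generated by all the $\M_{q,\alpha}$. We write $H(P)$ for the largest modulus of a coefficient of an integer polynomial $P$. Adamczewski and Faverjon \cite{AF25} proved the following inequality (see also \cite{AF26a,AF26b}).

\begin{thmA}
Let $\xi=(\xi_1,\ldots,\xi_m)$ belong either to $\E^m$ or to $\M_{q,\alpha}^m$. There exist $\tau\geq0$, $C_2>0$ and, for every $d\geq1$, a number $C_1>0$, such that every $P\in\Z[X_1,\ldots,X_m]$ of degree at most $d$ satisfies
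$$
P(\xi)=0\quad\text{or}\quad |P(\xi)|\geq C_1H(P)^{-C_2d^\tau}.
$$
\end{thmA}

Here $\tau$ is the transcendence degree over $\Q(z)$ of the differential or difference field generated by functions representing the $\xi_i$. Two features limit the scope of this result.

\begin{itemize}
\item[(i)] The numbers $\xi_i$ must all be of the same kind. Nothing is said about a number such as $e+\sum_{n\geq0}2^{-2^n}$.
\item[(ii)] The exponent $\tau$ is attached to the functions. It can be much larger than the transcendence degree of the numbers.
\end{itemize}

Our first main result removes both limitations.

\begin{thm}\label{thm:optimal}
Let $\xi_1,\ldots,\xi_m$ belong to the field generated by $\E\cup\M_{q,\alpha}$, and set $t:={\rm tr.deg}_{\mathbb Q}(\xi_1,\ldots,\xi_m)$. There exist $C_2>0$ and, for every $d\geq1$, a number $C_1>0$, such that every $P\in\Z[X_1,\ldots,X_m]$ of degree at most $d$ satisfies
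$$
P(\xi_1,\ldots,\xi_m)=0\quad\text{or}\quad |P(\xi_1,\ldots,\xi_m)|\geq C_1H(P)^{-C_2d^t}.
$$
\end{thm}

\begin{rem}
By the box principle, $d^t$ cannot be replaced by a function of smaller order. The constant $C_1$ given by our proof is not effective, because we use the Subspace Theorem.
\end{rem}

The second result allows any number of bases and points, as well as algebraic extensions. In this generality we do not control the growth of the exponent with the degree.

\begin{thm}\label{thm:general}
Let $\xi_1,\ldots,\xi_m$ be algebraic over the field generated by $\E\cup\M$, and let $d\geq1$. There exist $C_1,C_2>0$ such that every $P\in\Z[X_1,\ldots,X_m]$ of degree at most $d$ satisfies
$$
P(\xi_1,\ldots,\xi_m)=0\quad\text{or}\quad |P(\xi_1,\ldots,\xi_m)|\geq C_1H(P)^{-C_2}.
$$
\end{thm}

Both theorems rest on the following inequality, which separates the two kinds of values. It says that a mixed linear form can be very small only if all its components along independent $E$-values are small. We let $|x|$ denote the maximum norm.

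\begin{thm}\label{thm:separation}
Let $\K$ be a number field and let $\mathcal A\subset\E$ and $\mathcal B\subset\M$ be finitely generated $\K$-algebras. There exists $C>0$ with the following property. Let $\eta_1,\ldots,\eta_J\in\mathcal A$ be linearly independent over $\Q$, and let $Y_1,\ldots,Y_J$ be linear forms in $n$ variables with coefficients in $\mathcal B$. Then there exists $c>0$ such that, for all non-zero $x\in\Z^n$,
$$
\Big|\sum_{j=1}^J\eta_jY_j(x)\Big|\geq c\,|x|^{-Cn}\min\Big\{1,\max_j|Y_j(x)|\Big\}^{C}.
$$
\end{thm}

It is essential that $C$ depends only on the two algebras, and not on $n$, on the $\eta_j$ or on the $Y_j$. The case $n=1$, $x=1$ says that $\E$ and $\M$ are linearly disjoint over $\Q$.

Taking $m=1$ in Theorems~\ref{thm:optimal} and \ref{thm:general} gives the following consequence.

\begin{coro}\label{coro}
Every transcendental element of the field generated by $\E\cup\M_{q,\alpha}$ is an $S$-number. No number which is algebraic over the field generated by $\E\cup\M$ is a $U$-number.
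\end{coro}

For example, if $\theta$ is a non-zero automatic real number, then $e+\theta$, $e^{\sqrt2}\theta$ and $J_0(1)/\theta$ are $S$-numbers. The special case of elements of $\E\cup\M_{q,\alpha}$ is Conjecture~2.1 of \cite{AF25}.

\subsection{Organization of the paper}
Section~\ref{sec:def} fixes the terminology. Theorem~\ref{thm:separation} is proved in Section~\ref{sec:separation}. It reduces Theorems~\ref{thm:general} and \ref{thm:optimal} to statements on $M$-values, which we establish in Sections~\ref{sec:general} and \ref{sec:optimal}. Earlier work, and the origin of the tools we use, are discussed in Section~\ref{sec:history}.

\section{Main definitions}\label{sec:def}

\subsection{$E$-functions}
An $E$-function is a series $\sum a_nz^n/n!\in\Q[[z]]$ which is annihilated by a non-zero linear differential operator over $\Q(z)$, and such that the conjugates of $a_n$ and a common denominator of $a_0,\ldots,a_n$ grow at most exponentially. By Andr\'e's theorem \cite{An00}, every finite subset of $\E$ is contained in the set of coordinates of $\f(1)$, for some vector $\f$ of $E$-functions satisfying
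\begin{equation}\label{eq:Esystem}
\f'=A\f,\qquad A\in\mathcal M_m(\Q(z))\text{ without pole at }1.
\end{equation}

\subsection{$M$-functions}
An $M_q$-function is a series $f\in\Q[[z]]$ such that $f(z),f(z^q),f(z^{q^2}),\ldots$ are linearly dependent over $\Q(z)$. It converges near $0$ and is meromorphic in the unit disk. Its coefficients, like those of an $E$-function, lie in a number field. By \cite[\S5]{AF25}, every finite subset of $\M_{q,\alpha}$ is contained in the set of coordinates of $\f(\alpha)$, for some vector $\f$ of $M_q$-functions which satisfies, after $q$ is replaced by one of its powers,
\begin{equation}\label{eq:Msystem}
\f(z)=A(z)\f(z^q),
\end{equation}
where $A\in{\rm GL}_m(\Q(z))$ is defined and invertible at all the points $\alpha^{q^k}$. Iterating, we get
\begin{equation}\label{eq:iterate}
\f(\alpha)=a_k\f(u_k),\qquad u_k:=\alpha^{q^k},\quad a_k:=A(u_0)\cdots A(u_{k-1}).
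\end{equation}

\subsection{Mahler's classification}
Let $w_d(\xi)$ be the supremum of the $w$ such that $0<|P(\xi)|<H(P)^{-w}$ for infinitely many $P\in\Z[X]$ of degree at most $d$. A transcendental number $\xi$ is an $S$-number if $w_d(\xi)=O(d)$, a $U$-number if some $w_d(\xi)$ is infinite, and a $T$-number otherwise.

\subsection{Heights}
Let $\K\subset\C$ be a number field of degree $D$. Its absolute values are normalized so that, for $y\in\K^n$, the number $h(y):=\sum_v\log\max\{1,|y|_v\}$ is the absolute logarithmic height of $(1:y)$. We have $|y|\leq e^{Dh(y)}$, and Liouville's inequality reads $|\beta|\geq e^{-Dh(\beta)}$ for $\beta\in\K^\times$. In \eqref{eq:iterate}, $h(a_k)=O(q^k)$.

We use the Subspace Theorem in the following form \cite[Thm.\ 7.2.2]{BG}. Let $S$ be a finite set of places and $\varepsilon>0$. For $v\in S$, let $L_{v,1},\ldots,L_{v,n}$ be independent linear forms with algebraic coefficients in $\K_v$. There is $c>0$ such that every $y\in\K^n$ outside a finite union of proper subspaces satisfies
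\begin{equation}\label{eq:subspace}
\prod_{v\in S}\prod_{i=1}^n|L_{v,i}(y)|_v\prod_{v\notin S}|y|_v^n\geq c\,e^{-\varepsilon h(y)}.
\end{equation}

\section{Proof of Theorem~\ref{thm:separation}}\label{sec:separation}

\subsection{Strategy of proof}
We first show that points at which a very large proportion of independent linear forms with coefficients in $\E$ are small must lie in a proper subspace. Starting from one small mixed form $Y$, we then replace the $M$-values by the expansions \eqref{eq:iterate} and multiply by monomials. This produces many small forms with coefficients in $\E$. The difficulty is to show that most of them are independent modulo the unknown relations among the monomials. Since a rank can only drop under specialization, it is enough to prove this after the $E$-values have been specialized to algebraic numbers. There the Subspace Theorem applies.

\subsection{Linear forms with coefficients in $\E$}

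\begin{prop}\label{prop:E}
Let $\K$ be a number field of degree $D$, and let $\f$ and $A$ be as in \eqref{eq:Esystem}, with coefficients in $\K$. Let $\ell_1,\ldots,\ell_{n-s}$ be independent linear forms in $n$ variables with coefficients in $\K(\f(1))$, where $s\leq n/(50D)$. There is a proper subspace $W$ of $\K^n$ which contains, for every large $L$, all $y\in\K^n$ such that
$$
h(y)\leq L\quad\text{and}\quad\max_i|\ell_i(y)|\leq e^{-11DL}.
$$
\end{prop}

The proof is a variant of the graded Pad\'e construction of \cite{Ch84,FR2}. For $s=0$, Liouville's inequality gives $y=0$, so we assume that $s\geq1$. Let $G$ be an $n\times s$ matrix of polynomials over $\K$, of degree at most $b_0$, such that the columns of $G(\f(1))$ form a basis of the common kernel of the $\ell_i$.

Let $M$ be an $m\times m$ matrix of indeterminates. Let $V$ be the space of rows of $n$ elements of $\K[M]$ of degree at most $b$, and $V'$ the space of rows of $s$ elements of degree at most $b+b_0$. We fix $b$ so large that $\dim V'\leq\dim V/(25D)$. Set
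$$
\Psi(P):=P\,G(M\f(z)),\qquad \nabla:=\frac{\partial}{\partial z}-\sum_{i,j}(MA)_{ij}\frac{\partial}{\partial M_{ij}}.
$$
The map $\Psi$ goes from $\K((z))\otimes V$ to $\K((z))\otimes V'$, and the entries of its matrix are $E$-functions. It commutes with $\nabla$, because $\nabla(M\f)=0$. We set $\Theta:=p_0\nabla$, where $p_0\in\mathcal O_\K[z]$ is such that $p_0(1)\neq0$ and $p_0A$ has entries in $\mathcal O_\K[z]$.

Let $\N$ be a non-zero $\nabla$-stable $\K(z)$-subspace of $\K(z)\otimes V$. We write $\mu(\N)$ for its dimension and $\sigma(\N)$ for the rank of $\Psi$ on $\K((z))\otimes\N$. A Pl\"ucker coordinate of $\N$ of minimal order at $1$ determines a reduced echelon basis $(v_i)$ of $\N$, which has no pole at $1$. We let $\N(1)\subset V$ be the span of the $v_i(1)$. The next statement is a form of Shidlovskii's lemma.

\begin{lem}\label{lem:shid}
There is a constant $c_0$ with the following property. Let $P\in\K[z]\otimes V$ be non-zero, of degree at most $N$ in $z$, with $\Psi(P)=O(z^T)$. Let $\N$ be the smallest stable subspace containing $P$, and let $\lambda$ be a linear form on $V$ which is not zero on $\N(1)$. Then $\lambda((\Theta^jP)(1))\neq0$ for some $j$ with
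$$
0\leq j\leq\mu(\N)N-\sigma(\N)T+c_0.
$$
\end{lem}

\begin{proof}
In this proof, ``bounded'' means bounded independently of $\N$, $P$, $N$, $T$ and $\lambda$. Near $1$, the space $\N$ is spanned by horizontal sections. The entries of the $v_i$ are, up to sign, ratios of Pl\"ucker coordinates. They are therefore quotients of two elements of the finite-dimensional $\C$-space $\mathcal G$ spanned by the minors of a fundamental matrix of $\nabla$. Expanding these two elements in a fixed basis of the $\C(z)$-span of $\mathcal G$, we see that the entries of the $v_i$ have bounded degree.

Let $\Gamma$ be the matrix with rows $\Psi(v_i)$. After multiplication by a polynomial of bounded degree, its minors lie in a fixed finite-dimensional $\C$-space of power series. Hence its non-zero minors have bounded order at $0$.

Write $\mu:=\mu(\N)$ and $\sigma:=\sigma(\N)$. Let $\Pi$ be the matrix whose rows are the coordinates of $P,\Theta P,\ldots,\Theta^{\mu-1}P$ in the basis $(v_i)$. It has a non-zero determinant and polynomial entries of degree at most $N+O(1)$, and $\Pi\Gamma=O(z^{T-\mu})$. Complete $\sigma$ independent columns of $\Gamma$ into an invertible matrix by adding unit vectors, and take determinants. We find that $\det\Pi$ has order at least $\sigma T-O(1)$ at $0$. So its order at $1$ is at most $\mu N-\sigma T+O(1)$.

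Extend $\lambda$ to a horizontal linear form $\lambda_z$ near $z=1$. If $\lambda((\Theta^jP)(1))=0$ for all $j<J$, then $\lambda_z(P)$ has order at least $J$ at $1$. Thus $\Pi\cdot(\lambda_z(v_i))_i=O((z-1)^{J-\mu})$. The column $(\lambda_z(v_i))_i$ does not vanish at $1$, so Cramer's rule shows that $\det\Pi$ has order at least $J-\mu$ at $1$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:E}]
Among the non-zero stable subspaces for which $\sigma(\N)/\mu(\N)$ is minimal, we fix one of minimal dimension. Call it $\N$, with invariants $\sigma$ and $\mu$. Comparison with the whole space gives $\sigma/\mu\leq1/(25D)$.

Expand the elements of $V$ in powers of the entries of $M-{\rm I}_m$. Choose a monomial of least degree whose coefficient $\pi(P)\in\K^n$ is non-zero for some $P\in\N(1)$, and set
$$
W:=\{y\in\K^n:\pi(P)y=0\text{ for all }P\in\N(1)\}.
$$
By minimality, if $P\in\N(1)$, then $\pi(P)G(\f(1))$ is the coefficient of the same monomial in $P\,G(M\f(1))$.

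We claim that, for all large $N$ and all $y\notin W$, there is a row $p\in\mathcal O_\K^n$, all of whose conjugates have norm at most $N^{3N}$, such that
\begin{equation}\label{eq:claim}
py\neq0\quad\text{and}\quad|p\,G(\f(1))|\leq N^{(3-11D)N}.
\end{equation}
If $\sigma=0$, we can take $p$ in a fixed basis of $\pi(\N(1))$. Otherwise, choose $0<\varepsilon<1/(2\mu)$ so small that the interval $(\sigma/\mu,\sigma/((1-2\varepsilon)\mu)]$ contains no fraction with denominator at most $\dim V$. Set $T:=\lfloor(1-\varepsilon)\mu N/\sigma\rfloor\geq11DN$. Clear the denominators of the $v_i$ to get $\tilde v_i\in\mathcal O_\K[z,M]^n$, and consider
$$
P=\sum_{i=1}^\mu\sum_{k=0}^Np_{ik}\frac{N!}{k!}z^k\tilde v_i .
$$
On $\N$, all coordinates of $\Psi$ are fixed $\K((z))$-linear combinations of $\sigma$ of them. Hence $\Psi(P)=O(z^T)$ follows from $\sigma T+O(1)$ linear equations. By the growth conditions on $E$-functions, Siegel's lemma gives a non-zero solution with $p_{ik}\in\mathcal O_\K$ of house $e^{O(N)}$.

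Let $\N'\subset\N$ be the stable subspace generated by $P$. Lemma~\ref{lem:shid} gives $\sigma(\N')T\leq\mu(\N')N+O(1)$. For large $N$, the choice of $\varepsilon$ forces $\sigma(\N')/\mu(\N')=\sigma/\mu$, whence $\N'=\N$. Applying the lemma again, we find $j\leq\varepsilon\mu N+O(1)\leq N$ such that $p:=\pi((\Theta^jP)(1))$ satisfies $py\neq0$. The coefficients of $\Theta^jP$ have house at most $N^{2N}e^{O(N)}$. The coefficient of $z^k$ in $\Psi(P)$ is zero for $k<T$, and has norm at most $N!\,e^{O(k)}/k!$ otherwise. Cauchy's inequalities then bound $\Psi(\Theta^jP)=\Theta^j\Psi(P)$ at $z=1$ by $N^{2N-T}e^{O(N)}$. This proves the claim.

Now let $y\notin W$ satisfy the inequalities of the proposition, and let $N$ be the largest integer with $N\log N\leq L$. We can write $y=G(\f(1))y'+y''$ with $|y'|=O(e^{DL})$ and $|y''|=O(e^{-11DL})$. By \eqref{eq:claim}, $|py|=O(e^{(4-10D)L})=O(e^{-6DL})$. On the other hand, $h(py)\leq4L+\log n$. This contradicts Liouville's inequality when $L$ is large.
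\end{proof}

\subsection{Linear forms at $S$-unit points}
From now on we work with infinite sequences, whose index we omit, and with a parameter $L$ tending to infinity along the sequence. We call a sequence of points of $\K^N$ \emph{reduced} if every polynomial over $\Q$ vanishes either at finitely many of its terms or at all but finitely many. By a diagonal argument, every sequence has a reduced subsequence.

Let $u=(u_1,\ldots,u_r)$ be a sequence of tuples of $S$-units of $\K$ such that
$$
h(u)=O(L)\quad\text{and}\quad-\log|u_l|/L\to\gamma_l>0\qquad(1\leq l\leq r).
$$
The \emph{weight} of $u^\nu$ is $\gamma_1\nu_1+\cdots+\gamma_r\nu_r$. All other variables have weight zero.

\begin{lem}\label{lem:units}
Let $y$ be a sequence of vectors over $\K$ with $h(y)\leq\lambda L$. Let $\mathfrak B$ be a finite set of monomials $u^\nu y_j$, no non-trivial $\K$-linear combination of which vanishes infinitely often. Let $T'<T$, and let $\mathcal L$ be a $\Q$-space of linear combinations of $\mathfrak B$, each of which is $O(e^{-TL})$. Then the projection of $\mathcal L$ on the monomials of weight $<T'$ has dimension at most
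$$
\frac{D\lambda\,\#\mathfrak B}{T-T'}\,\cdot
$$
\end{lem}

\begin{proof}
Let $\rho$ be this dimension. We can replace $\rho$ monomials of weight $<T'$ by $\rho$ elements of $\mathcal L$ and still have a basis of the span of $\mathfrak B$. We apply \eqref{eq:subspace} over $\K(\sqrt{-1})$ to the vector of values of $\mathfrak B$. We use the new basis at the place given by the inclusion in $\C$, and the coordinates at the other places above $S$.

At every place, $|u^\nu y_j|_v\leq|u^\nu|_v\max\{1,|y|_v\}$. The form replacing $u^\nu y_j$ eventually has modulus at most $|u^\nu|e^{-(T-T')L}$. By the product formula for the $u^\nu$, the left-hand side of \eqref{eq:subspace} is at most
$$
\exp\big((\lambda\,\#\mathfrak B-\rho(T-T')/D)L\big).
$$
Our vectors have height $O(L)$ and leave every proper subspace. Letting $\varepsilon$ tend to $0$ gives the result.
\end{proof}

\subsection{Counting monomials}
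Let $\Sigma$ be a set of monomials in $U_1,\ldots,U_r$, $A_0,\ldots,A_p$, $X_0,\ldots,X_n$ which contains all divisors of its elements. We give $U_l$ a weight $\gamma_l\in(0,1]$. Let $N_{b,k}(T)$ count the elements of $\Sigma$ of weight $<T$, of degree $b$ in the $A_i$ and of degree $k$ in the $X_i$.

\begin{lem}\label{lem:count}
For $b,k\geq1$, we have
\begin{equation}\label{eq:ratio}
N_{b,k-1}(T)\geq\frac{k}{k+n}N_{b,k}(T),\qquad N_{b-1,k}(T)\geq\frac{b}{b+p}N_{b,k}(T).
\end{equation}
For $b,k\geq0$ and $0<T'\leq T$, we have
\begin{equation}\label{eq:doubling}
N_{b,k}(T)\leq\Big(\frac{T+r}{T'}\Big)^rN_{b,k}(T').
\end{equation}
\end{lem}

\begin{proof}
Count the pairs $(\mathfrak m,i)$ such that $X_i\mathfrak m$ is counted by $N_{b,k}(T)$, with multiplicity the exponent of $X_i$ in $X_i\mathfrak m$. The total is $kN_{b,k}(T)$, and each $\mathfrak m$ contributes at most $k+n$. This gives the first inequality, and the second is proved in the same way.

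For \eqref{eq:doubling}, fix the exponents of the $A_i$ and $X_i$, and let $\Omega$ be the union of the cubes $\nu+[0,1)^r$ over the corresponding exponents $\nu$ of $U$. Let $v(T)$ be the volume of the part of $\Omega$ of weight $<T$. The number of $\nu$ of weight $<T$ lies between $v(T)$ and $v(T+r)$. Moreover, $v(T)/T^r$ is non-increasing, since $\Omega$ is star-shaped about $0$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:separation}}\label{sec:end}
Enlarging $\K$ and the two algebras, we may assume that $\mathcal A=\K[\f(1)]$ with $\f$ as in Proposition~\ref{prop:E}, and that $\mathcal B$ is generated by the coordinates of vectors $\f_1(\alpha_1),\ldots,\f_r(\alpha_r)$, $r\geq1$, attached to systems \eqref{eq:Msystem} with bases $q_l$. All these data are defined over $\K$. The constants $c_i$, and those implied by $\ll$, depend only on these data. Let $\Lambda$ be an integer which is large in terms of the same data. We prove the theorem with $C:=T:=\Lambda^3$.

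Set $Y:=\sum\eta_jY_j$ and suppose that no $c$ is suitable. For $c=1,1/2,1/3,\ldots$, choose $x$ violating the inequality, and write its right-hand side as $e^{-TL}$. We get a sequence with $L\to\infty$ and
$$
n\log|x|\leq L,\qquad\max_j|Y_j(x)|\geq e^{-L},\qquad|Y(x)|\leq e^{-TL}.
$$
By the Nullstellensatz, there are $\Q$-algebra homomorphisms $\varphi_1,\ldots,\varphi_J$ from $\Q[\f(1)]$ to $\Q$ such that $(\varphi_i(\eta_j))$ is invertible. Along a subsequence, one of them, say $\varphi$, satisfies
\begin{equation}\label{eq:Ystar}
|Y^*(x)|\geq e^{-2L},\qquad\text{where }Y^*:=\sum_j\varphi(\eta_j)Y_j.
\end{equation}

\subsubsection*{The monomials}
Write the coefficients of the $Y_j$ as polynomials of degree at most $g$, with $g\geq1$, in the generators of $\mathcal B$. For each $l$, apply \eqref{eq:iterate} to $\f_l$ at an iterate $u_l$ of $\alpha_l$ such that
$$
L/(gq_l)<-\log|u_l|\leq L/g.
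$$
Let $a\in\K^p$ list the entries of the $r$ resulting matrices, so that $h(a)\ll L/g$. We may assume that $-\log|u_l|/L\to\gamma_l\in(0,1]$ and that $(u,a,x)$ is reduced. Set
$$
b:=(\Lambda p+1)g,\qquad k:=\Lambda n.
$$
The monomials of degree at most $b$ in $a$ and at most $k$ in $x$ form a vector of height $\ll\Lambda L$. In particular, their moduli are at most $e^{c_1\Lambda L}$.

Let $\p\subset\K[U,A_0,\ldots,A_p,X_0,\ldots,X_n]$ be generated by the polynomials which are bihomogeneous in $(A,X)$ and eventually vanish at $(u,(1,a),(1,x))$. The parts of lowest weight of the elements of $\p$ generate an ideal. Let $\Sigma$ be its set of standard monomials for some monomial order. This set contains all divisors of its elements. Its elements of weight $<T$ form a basis of the quotient of the polynomial ring by $\p$ and by the $U^\nu$ of weight $\geq T$.

Let $\mathfrak B$ and $\mathfrak B^-$ be the sets of these elements in bidegrees $(b,k)$ and $(b-g,k-1)$, respectively. In each set, no non-trivial linear combination vanishes infinitely often. The set $\mathfrak B$ is not empty, because $A_0^bX_0^k$ takes the value $1$, while the monomials of the same bidegree and of weight $\geq T$ tend to $0$. By \eqref{eq:ratio},
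\begin{equation}\label{eq:Bminus}
\#\mathfrak B^-\geq(1-2/\Lambda)\,\#\mathfrak B.
\end{equation}

By \eqref{eq:iterate}, $Y_j(x)$ is the value of a convergent series in $U$ whose coefficients are forms of bidegree $(g,1)$ over $\K$. Multiplication by this series in the above quotient defines a $\K$-linear map $\Phi_j$ from the span of $\mathfrak B^-$ to the span of $\mathfrak B$. For every fixed complex combination $F$ of $\mathfrak B^-$, the values along the sequence satisfy
\begin{equation}\label{eq:mult}
\Phi_j(F)=F\cdot Y_j(x)+O(e^{-(T-c_2\Lambda)L}).
\end{equation}

\subsubsection*{The rank estimate}
Set $\Phi:=\sum\eta_j\Phi_j$ and $\Phi^*:=\sum\varphi(\eta_j)\Phi_j$. The kernel of $\Phi^*$ is defined over $\Q$. By \eqref{eq:Ystar} and \eqref{eq:mult}, its elements are $O(e^{-(T-\Lambda^2)L})$. By Lemma~\ref{lem:units}, its projection on the monomials of weight $<T-2\Lambda^2$ has dimension $\ll\#\mathfrak B^-/\Lambda$. By \eqref{eq:doubling}, the number of remaining monomials of $\mathfrak B^-$ satisfies the same bound. Thus $\dim\ker\Phi^*\ll\#\mathfrak B^-/\Lambda$.

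The minors of $\Phi^*$ are the images under $\varphi$ of the minors of $\Phi$. Together with \eqref{eq:Bminus}, this gives
\begin{equation}\label{eq:rank}
{\rm rank}\,\Phi\geq{\rm rank}\,\Phi^*\geq(1-c_3/\Lambda)\,\#\mathfrak B.
\end{equation}

\subsubsection*{Conclusion}
Let $\mathfrak B_0$ consist of the elements of $\mathfrak B$ of weight $<T/c_4$, and let $y$ be the vector of their values. Since $h(u_l)\ll-\log|u_l|$, we can choose $c_4\geq1$ independently of $\Lambda$ so that, eventually,
$$
h(y)\leq L':=TL/(22D).
$$
By \eqref{eq:doubling}, $\#\mathfrak B\ll\#\mathfrak B_0$. Work over $\K(\f(1))$, and intersect the image of $\Phi$ with the span of $\mathfrak B_0$. By \eqref{eq:rank}, we obtain a space of linear forms in $y$ of codimension $\ll\#\mathfrak B_0/\Lambda$. This is at most $\#\mathfrak B_0/(50D)$ for large $\Lambda$.

By \eqref{eq:mult} and the bound on $Y(x)$, each form in a basis of this space eventually has modulus at most $e^{-TL/2}=e^{-11DL'}$. Proposition~\ref{prop:E} now shows that $y$ eventually lies in a fixed proper subspace. This contradicts the independence of $\mathfrak B_0$ and proves the theorem. \qed

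\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

\begin{prop}\label{prop:Mall}
Let $Y$ be a linear form with coefficients in $\M$. There exist $c,w>0$ such that every integer vector $x$ satisfies $Y(x)=0$ or $|Y(x)|\geq c|x|^{-w}$.
\end{prop}

\begin{proof}
Otherwise there is a sequence with $L:=\log|x|\to\infty$, $Y(x)\neq0$ and $\log|Y(x)|/L\to-\infty$. Choose $u$ and $a$ as in Section~\ref{sec:end}, with $(u,a,x)$ reduced. Let $\p_0\subset\K[U]$ be the prime ideal of the polynomials which eventually vanish at $u$.

This ideal is homogeneous for the weight. Indeed, let $F_0$ be the part of lowest weight $w_0$ of some $F\in\p_0$. Then $F_0(u)=O(e^{-(w_0+\varepsilon)L})$ for some $\varepsilon>0$. Apply Lemma~\ref{lem:units}, with $\lambda=0$, to a maximal set of monomials of weight $w_0$ which are independent modulo $\p_0$. It gives $F_0\in\p_0$.

Hence $\mathcal O:=\K[U]/\p_0$ is a graded domain. It has a basis of standard monomials, so the dimension $N(T)$ of its part of weight $<T$ satisfies \eqref{eq:doubling}. Among the monomials in $(a,x)$ which occur in the expansion of $Y(x)$, choose a maximal family $y_1,\ldots,y_\rho$ that is linearly independent over $\mathcal O$. There are $F\in\K[U]\setminus\p_0$ and convergent series $\phi_i\in\K[[U]]$ such that, eventually,
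$$
F(u)Y(x)=\phi_1(u)y_1+\cdots+\phi_\rho(u)y_\rho.
$$
The left-hand side is not zero and $\p_0$ is finitely generated. So some $\phi_i$ has a homogeneous part outside $\p_0$, say of weight $w_1$.

Let $T$ be large. Multiply the right-hand side by the elements of $\mathcal O$ and truncate at weight $2T$. We obtain a space of combinations of $\rho N(2T)$ independent monomials, and each of these combinations is $O(e^{-3TL/2})$. Since $\mathcal O$ is a graded domain, the projection of this space on the weights $<T$ has dimension at least $N(T-w_1)$. Lemma~\ref{lem:units} gives $N(T-w_1)=O(N(2T)/T)$. This contradicts \eqref{eq:doubling} as $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Choose $\K$, $\mathcal A$ and $\mathcal B$ as in Theorem~\ref{thm:separation} so that the $\xi_i$ are algebraic over the fraction field $\mathbb F$ of $\mathcal A\mathcal B$. We may assume that $\K$ is algebraically closed in the fraction field of $\mathcal A$. Then elements of $\mathcal A$ which are linearly independent over $\K$ remain so over $\Q$. Thus every linear form with coefficients in $\mathcal A\mathcal B$ can be written $\sum\eta_jY_j$ as in Theorem~\ref{thm:separation}. By that theorem and Proposition~\ref{prop:Mall}, its non-zero values at integer vectors $x$ are at least $c|x|^{-w}$ in modulus, for some $c,w>0$.

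Let $\nu:=[\mathbb F(\xi):\mathbb F]$ and assume that $P(\xi)\neq0$. The norm of $P(\xi)$ over $\mathbb F$ is non-zero and is $O(H(P)^{\nu-1}|P(\xi)|)$. Up to a fixed denominator, it is the value of a fixed linear form over $\mathcal A\mathcal B$ at the vector of monomials of degree $\nu$ in the coefficients of $P$. The theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:optimal}}\label{sec:optimal}

We fix a system \eqref{eq:Msystem} and the point $\alpha$. We need a measure for $M$-values whose exponent is uniform in their algebraic coefficients, because these coefficients will come from specializations of $E$-values.

\begin{prop}\label{prop:M}
Given $D\geq1$ and $t\geq0$, there exists $C>0$ with the following property. Let $\K$ be a number field of degree at most $D$ containing $\alpha$ and the coefficients of $A$. Let $\zeta_0,\ldots,\zeta_t$ be $\K$-linear combinations of the coordinates of $\f(\alpha)$ which satisfy no non-trivial homogeneous relation over $\Q$. For every $d\geq1$, there exists $c>0$ such that
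$$
|P(\zeta_0,\ldots,\zeta_t)|\geq c\,e^{-Cd^th(P)}
$$
for all non-zero forms $P$ of degree $d$ over $\K$.
\end{prop}

For $t=0$ this is Liouville's inequality, so we assume that $t\geq1$. In Sections~\ref{sec:orbit} to \ref{sec:arith}, the constants implied by $\ll$ depend only on the system, $\alpha$, $t$ and $D$.

\subsection{The closure of the orbit}\label{sec:orbit}
The points $(u_k,a_k)$ of \eqref{eq:iterate} form an orbit of the map
$$
\sigma(z,M):=(z^q,MA(z)).
$$
Ghioca and Xie \cite[Thm.\ 1.2]{GX} proved the dynamical Mordell--Lang conjecture for maps that are linear in the fibres over an endomorphism of $\mathbb P^1$ of degree at least $2$. Thus, for every subvariety, the set of $k$ for which it contains $(u_k,a_k)$ is the union of a finite set and of finitely many arithmetic progressions.

Let $\mathcal V$ be an irreducible variety over $\Q$, of minimal dimension, containing infinitely many points of the orbit. It contains those indexed by some progression, and every infinite set of them is dense in $\mathcal V$. We keep only these points and replace $\sigma$, $q$ and $A$ by the corresponding iterates. Then $\sigma$ induces a dominant rational self-map of $\mathcal V$.

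Let $\R$ be the coordinate ring of the generic fibre of $\mathcal V$ over the $z$-line, and let $\mathcal K$ be its fraction field. We also write $\sigma$ for the induced endomorphism of $\mathcal K$. Let $\R_b$ be the $\Q(z)$-span of the monomials of degree at most $b$ in $M$. Since $A$ is invertible, $\sigma$ maps a basis of $\R_b$ to a basis of $\R_b$. In particular, it preserves linear independence over $\Q(z)$.

Choose linear forms $y_1,\ldots,y_g$ in $M$, with integer coefficients, such that $\R$ is finite over the polynomial ring $\Q(z)[y]$. Then $\mathcal K$ is a function field in one variable over $\mathcal K_0:=\Q(y)$. We fix a place above $z=0$, with completion $\widehat{\mathcal K}$ and valuation $\val$ such that $\val z=1$. We normalize the product formula of $\mathcal K$ so that the absolute value at this place is $e^{-\val}$.

\begin{lem}\label{lem:inject}
The natural map $\Q((z))\otimes_{\Q(z)}\R\to\widehat{\mathcal K}$ is injective.
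\end{lem}

\begin{proof}
Let $\mathcal K_1$ be the algebraic closure of $\Q(z)$ in $\mathcal K$. As $\sigma$ maps a basis of $\mathcal K_1$ to a basis of $\mathcal K_1$, the corresponding cover of the line is isomorphic to its pull-back under $z\mapsto z^q$. Its finite set of branch points in $\C^\times$ equals its own preimage, and is therefore empty. Hence $\mathcal K_1=\Q(z^{1/e})$ for some $e$. This field is linearly disjoint from $\Q((z))$, and $\mathcal K$ is regular over it. So the tensor product is a domain. It is integral over $\Q((z))[y]$, on which the map is injective. The lemma follows.
\end{proof}

On the finite-dimensional space $\Q((z))\otimes\R_b$, the valuation thus differs by a bounded amount from the least order of the coordinates in a basis. Consequently, for non-zero $F$ in this space and $j\geq0$,
\begin{equation}\label{eq:val}
\val(\sigma^jF)=q^j(\val F+O_b(1)).
\end{equation}
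Write $\zeta_i=\ell_i(\f(\alpha))$ with $\ell_i$ linear, and set $\omega_i:=\ell_i(M\f(z))$. The point $\omega=(\omega_0,\ldots,\omega_t)$ is fixed by $\sigma$ and takes the value $\zeta$ at $(u_k,a_k)$.

\subsection{A multiplicity lemma}
For a non-zero form $Q\in\mathcal K[X_0,\ldots,X_t]$, let $h(Q)$ be its projective height over $\mathcal K$, and set $\|Q\|_\omega:=|Q(\omega)|\,|Q|^{-1}|\omega|^{-\deg Q}$. Nesterenko attaches to every unmixed homogeneous ideal $I$ a degree $\deg I$, a height $h(I)\geq0$ and a value $|I(\omega)|$. All places of $\mathcal K$ being ultrametric, Propositions 4.7, 4.8, 4.11, 4.13 and Corollary 4.9 of \cite[Chap.\ 3]{NP01} give the following facts.

\begin{itemize}
\item[(a)] If $I=(P)$, then $\deg I=\deg P$, $h(I)\leq h(P)$ and $|I(\omega)|\leq\|P\|_\omega$.
\item[(b)] The numbers $\deg I$, $h(I)$ and $\log|I(\omega)|$ are the sums of the corresponding numbers for the associated primes of $I$, weighted by the exponents of the primary components.
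\item[(c)] Let $\p$ be prime of projective dimension $r\geq0$, and let $\rho$ be the projective distance from $\omega$ to its zeros. Then $\|Q\|_\omega\leq\rho$ for all forms $Q\in\p$, and
$$(r+1)\deg\p\cdot\log\rho\leq\log|\p(\omega)|+h(\p)+O(\deg\p).$$
\item[(d)] Let moreover $Q\notin\p$, and set $E:=h(\p)\deg Q+h(Q)\deg\p$. If $r\geq1$, there is an unmixed ideal $J$ of dimension $r-1$ with $\deg J\leq\deg\p\deg Q$, $h(J)\leq E$, and
$$
|J(\omega)|\leq
\begin{cases}e^E\|Q\|_\omega&\text{if }\rho<\|Q\|_\omega,\\ e^E|\p(\omega)|&\text{otherwise.}\end{cases}
$$
If $r=0$, the last inequality holds with $1$ in place of $|J(\omega)|$.
\end{itemize}

\begin{lem}\label{lem:mult}
There exists $C_0\ll1$ such that every non-zero form $P$ of degree $d\geq1$ over $\mathcal K$ satisfies
$$
-\log\|P\|_\omega\leq C_0d^th(P)+O_{d,\omega}(1).
$$
\end{lem}

\begin{proof}
Set $\delta:=\kappa d$, where $\kappa\ll1$ is a large integer to be chosen below. Let $N$ be large in terms of $\delta$ and $\omega$. Consider the forms $Q$ of degree $\delta$ whose coefficients lie in $\R_\delta$ and have polynomial coordinates of degree $<N$ in a fixed monomial basis. They form a $\Q$-space of dimension $N\binom{\delta+t}{t}\dim\R_\delta$. We have $Q(\omega)\in\Q((z))\otimes\R_{2\delta}$ and $\dim\R_{2\delta}\ll\dim\R_\delta$. By linear algebra, there is such a form $Q_0\neq0$ with $\val Q_0(\omega)\gg N\delta^t$.

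We have $Q_0(\omega)\neq0$. Otherwise, for all large $k$, the specialization of $Q_0$ at $(u_k,a_k)$ would vanish at $\zeta$, and hence identically. This contradicts the density of these points in $\mathcal V$.

Apply $\sigma^j$ to the coefficients of $Q_0$ to get a form $Q_j$, and set $S_j:=-\log\|Q_j\|_\omega$. Then $h(Q_j)\ll q^jN$, and \eqref{eq:val} gives $|S_j-q^j\val Q_0(\omega)|\ll q^jN$. For large $\kappa$, it follows that
\begin{equation}\label{eq:Qj}
S_j\to\infty,\qquad 0<S_{j+1}\leq4qS_j,\qquad h(Q_j)\ll\delta^{-t}S_j,
\end{equation}
with an implied constant independent of $\kappa$.

It suffices to rule out the existence of $S$, large in terms of $\delta$ and $S_0$, such that $\kappa\delta^th(P)\leq S\leq-\log\|P\|_\omega$. Given such an $S$ and an unmixed ideal $I$ of dimension $r$, set
$$
s(I):=\delta^r\big(\delta h(I)+\delta^{-t}S\deg I\big).
$$
Let $c\geq1$ be the constant appearing below, which does not depend on $\kappa$. Define $\kappa_0:=c+1$ and $\kappa_r:=c(\kappa_{r-1}+1)$, and take $\kappa\geq2\kappa_{t-1}$. By descending induction on $r$, we construct $I$ of dimension $r$ such that
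\begin{equation}\label{eq:induct}
\kappa_rs(I)\leq\min\{S,-\log|I(\omega)|\}.
\end{equation}
For $r=t-1$, we take $I=(P)$, which satisfies $s(I)\leq2S/\kappa$ by (a).

Suppose that \eqref{eq:induct} holds. By (b), it holds for a prime $\p$ of dimension $r$. Set $X:=\kappa_rs(\p)$. Both $X$ and, by (c), $-\log\rho$ are at least $\delta^{-t}S/t-O(1)>S_0$. Let $j$ be maximal with $S_j<\min\{X,-\log\rho\}$, and set $Q:=Q_j^{4q}$. Then $Q\notin\p$ by (c), and \eqref{eq:Qj} gives
$$
\|Q\|_\omega\leq\max\{e^{-X},\rho\},\qquad h(Q)\ll\delta^{-t}S.
$$
Apply (d). There is $c\ll1$ such that $E\leq c\,s(\p)$ and, if $r\geq1$, $s(J)\leq c\,s(\p)$. In both cases of (d),
$$
-\log|J(\omega)|\geq X-E\geq(\kappa_r-c)s(\p).
$$
For $r\geq1$, this gives \eqref{eq:induct} for $J$. For $r=0$, it reads $0\geq s(\p)$, which is absurd.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:M}}\label{sec:arith}
We first restate Lemma~\ref{lem:mult} over $\Q[y]$. Let $\beta_1=1,\beta_2,\ldots,\beta_e$ be monomials in $M$ forming a basis of $\mathcal K$ over $\mathcal K_0(z)$. Choose a non-zero $\Delta\in\Q[z,y]$ with $\Delta\R\subset\bigoplus_i\Q(z)[y]\beta_i$. Let $P_j$ denote the coefficients of a form $P$ of degree $d$, and let $x:=(\beta_iP_j)_{i,j}$, a vector with $n$ coordinates, say. Then
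\begin{equation}\label{eq:Yl}
\Delta\beta_lP(\omega)=Y_l(x)\qquad(1\leq l\leq e),
\end{equation}
where the $Y_l$ are fixed linear forms. After multiplying $\Delta$ by a power of $z$, their coefficients are polynomials in $y$, of degree at most $b_0$, whose coefficients are convergent series in $\Q[[z]]$.

Let $p=(p_{ij})\in\mathcal K_0[z]^n$ be non-zero of degree $<N$. Define a form $P$ over $\mathcal K$ by ${\rm Tr}(\beta_iP_j)=p_{ij}$, the trace being taken over $\mathcal K_0(z)$. Its height and the least valuation of its coefficients are $\ll N$. After extension of scalars to $\mathcal K_0((z))$, we have $Y_l(p)={\rm Tr}(\Delta\beta_lP(\omega))$. If all the $Y_l(p)$ have order at least $T$, then $\val P(\omega)\geq T-O_d(1)$. By Lemma~\ref{lem:mult}, there is thus a positive integer $C_3\ll1$ such that, for large $N$ and $T:=C_3d^tN$,
\begin{equation}\label{eq:injective}
p\mapsto(Y_l(p)\bmod z^T)_l\ \text{ is injective on vectors of degree }<N.
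\end{equation}

Set $s(b):=\binom{b+g}{g}$, and fix $b\geq b_0$ with $n(s(b)-s(b-b_0))\leq s(b)/2$. Let $\Lambda\ll1$ be a large integer. Let $N_0$ be large in terms of all the preceding data, and set $N:=\Lambda N_0$. We prove the proposition with $C:=2C_3\Lambda$.

If it fails, there is a sequence of non-zero forms $P$ over $\K$ with $h(P)\leq L_0$, $|P(\zeta)|\leq e^{-Cd^tL_0}$ and $L_0\to\infty$. Choose $k$ so that $L:=-\log|u_k|$ satisfies $L_0/(qN_0)<L\leq L_0/N_0$. Then $|P(\zeta)|\leq e^{-2TL}$. We evaluate $z$, $y$ and $x$ at $(u_k,a_k)$ and pass to a reduced subsequence. The monomials $y^\nu x_i$ with $|\nu|\leq b$ then form a vector $v$ with $h(v)\leq2qN_0L$.

Let $\mathcal F$ be the free $\Q[z]$-module on these monomials, and let $\mathcal M$ be its quotient by the elements which eventually vanish. The module $\mathcal M$ is torsion-free, hence free. Its rank $\rho$ is at least $s(b)$, because $x\neq0$ and our points are dense in $\mathcal V$. Let $\mathcal L\subset\mathcal F/z^T\mathcal F$ be spanned by the $z^iy^\nu Y_l$ with $|\nu|\leq b-b_0$. Let $\mathcal F'\subset\mathcal F$ be the space of elements of degree $<T-N$ in $z$. We make three estimates.

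\smallskip

\emph{The codimension of $\mathcal L+\mathcal F'$ in $\mathcal F/z^T\mathcal F$ is at most $\rho N/2$.} Consider the matrix over $\Q[y]$ whose rows list the coefficients of $z^{T-N},\ldots,z^{T-1}$ in the forms $z^iY_l$, $0\leq i<T$. Up to reordering, this is the matrix of the map \eqref{eq:injective}, so it has $nN$ independent rows. Multiplying them by the $y^\nu$ gives $nNs(b-b_0)$ elements of $\mathcal L$ which are independent modulo $\mathcal F'$. The codimension is thus at most $nN(s(b)-s(b-b_0))\leq\rho N/2$.

\smallskip

\emph{The image of $\mathcal L$ in $\mathcal M/z^T\mathcal M$ has dimension $\ll\rho N_0$.} Choose $\rho$ of the monomials $y^\nu x_i$ which form a basis of $\mathcal M/z\mathcal M$. Their products with $1,z,\ldots,z^{2T-1}$ form a basis $\mathfrak B$ of $\mathcal M/z^{2T}\mathcal M$. Each $z^iy^\nu Y_l$ is congruent modulo $z^{2T}$ to a combination of $\mathfrak B$. By \eqref{eq:Yl} and the bounds on $P(\zeta)$ and $h(v)$, this combination is $O(e^{-3TL/2})$ if $\Lambda$ is large. It remains to apply Lemma~\ref{lem:units} to the projection on the weights $<T$.

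\smallskip

\emph{The image of $\mathcal F'$ in $\mathcal M$ has dimension at most $\rho(T-N+J)$, where $J:=3qDN_0$.} It is enough to show that this image meets $z^{T-N+J}\mathcal M$ trivially. Both spaces are defined over $\K$. Take a $\K$-rational element of their intersection, and let $\theta$ be its value divided by $u_k^{T-N+J}$. Use its expression as a multiple of $z^{T-N+J}$ at the places $w$ with $|u_k|_w\leq1$, and its expression of degree $<T-N$ at the others. This gives
$$
|\theta|_w\leq c_w\max\{1,|v|_w\}\max\{1,|u_k|_w\}^{-J},
$$
with constants $c_w$ almost all equal to $1$. Since $Jh(u_k)\geq3qN_0L$, the product formula shows that $\theta$ is eventually zero.

\smallskip

As $\mathcal M/z^T\mathcal M$ has dimension $\rho T$, the three estimates give $N\ll N_0$, with an implied constant independent of $\Lambda$. This is false for large $\Lambda$, and the proposition is proved. \qed

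\subsection{End of the proof of Theorem~\ref{thm:optimal}}
Write $\xi_i=\zeta_i/\zeta_0$, where $\zeta_0,\ldots,\zeta_m$ are $\mathcal A$-linear combinations of the coordinates of $\f(\alpha)$. Here $\f$ satisfies \eqref{eq:Msystem}, and $\mathcal A\subset\E$ is finitely generated over a number field $\K$ over which the system and $\alpha$ are defined. As in Section~\ref{sec:general}, we take $\K$ algebraically closed in the fraction field of $\mathcal A$. Set $\mathcal B:=\K[\f(\alpha)]$.

Fix $d$. The monomials of degree $d$ in $\zeta$ span a $\mathbb Q$-space of dimension $n=O(d^t)$. Let $P$ have degree at most $d$ with $P(\xi)\neq0$, and let $\tilde P$ be its homogenization in degree $d$. Choosing a basis of the above space, we get a linear form $Y=\sum\eta_jY_j$ in $n$ variables as in Theorem~\ref{thm:separation}, independent of $P$, such that
$$
\tilde P(\zeta)=Y(x),\qquad x\in\Z^n,\qquad|x|=O_d(H(P)).
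$$
By Theorem~\ref{thm:separation}, it remains to bound $\max_j|Y_j(x)|$ from below by $c(d)H(P)^{-O(d^t)}$.

By Noether normalization, there is an integer $D_0$, independent of $d$, such that the $\K$-homomorphisms $\varphi:\mathcal A\to\Q$ whose image has degree at most $D_0$ are Zariski dense. We choose $\varphi_1,\ldots,\varphi_J$ among them so that $(\varphi_i(\eta_j))$ is invertible. By the case $n=1$ of Theorem~\ref{thm:separation}, each $\varphi_i$ extends to a homomorphism of $\mathcal A\mathcal B$ fixing $\mathcal B$. Since $Y(x)\neq0$, there is an $i$ such that $\zeta^*:=\varphi_i(\zeta)$ satisfies
$$
\tilde P(\zeta^*)=\sum_j\varphi_i(\eta_j)Y_j(x)\neq0.
$$
It suffices to bound this number from below.

The coordinates of $\zeta^*$ are linear combinations of those of $\f(\alpha)$ over the field $\K^*:=\varphi_i(\mathcal A)$. Let $\mathcal X$ be the Zariski closure over $\K^*$ of the projective point $\zeta^*$. Every homogeneous relation over $\K$ satisfied by $\zeta$ holds for $\zeta^*$, so $t^*:=\dim\mathcal X\leq t$. The variety $\mathcal X$ is a linear projection of the closure of the projective point $\f(\alpha)$. Its degree $\nu$ is therefore bounded independently of $\varphi_i$ and $d$.

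Choose linear forms $Z_0,\ldots,Z_{t^*}$ over $\K^*$ such that the homogeneous coordinate ring of $\mathcal X$ is finite, of rank $\nu$, over $\K^*[Z]$. The norm of $\tilde P$ is a non-zero form $P^*\in\K^*[Z]$ of degree $\nu d$, with $h(P^*)\leq\nu\log H(P)+O_d(1)$. Evaluating the characteristic equation of $\tilde P$ at $\zeta^*$ gives
$$
|P^*(Z(\zeta^*))|=O_d\big(H(P)^{\nu-1}|\tilde P(\zeta^*)|\big).
$$
Proposition~\ref{prop:M} applies to $Z(\zeta^*)$ with a constant $C$ that is independent of $d$. Hence $|\tilde P(\zeta^*)|\geq c(d)H(P)^{-O(d^t)}$, and the theorem is proved. \qed

\section{State of the art}\label{sec:history}

\subsection{The case of $E$-functions}
Lang \cite{La62} obtained a measure with exponent $O(d^m)$ for the $m$ values given by a full system of algebraically independent $E$-functions. Shidlovskii \cite{Sh89} treated subfamilies under additional assumptions. Fischler and Rivoal \cite{FR1} proved that $\E$ contains no $U$-number, and conjectured that its transcendental elements are $S$-numbers. The measure with exponent $O(d^\tau)$ for arbitrary values is due to Adamczewski and Faverjon \cite{AF25,AF26b}.

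Graded Pad\'e approximation was introduced by Chudnovsky \cite{Ch84} and developed by Zudilin \cite{Zu95}. Fischler and Rivoal \cite{FR2} used it to show that the irrational values at rational points of $E$-functions with rational coefficients have irrationality exponent $2$. Proposition~\ref{prop:E} relies on this construction. The choice of a submodule of minimal slope in its proof is modelled on the use of semistability by Faltings and W\"ustholz \cite{FW94}. Our constants are not sharp, and we do not obtain the exponent $2$ for numbers such as $e^{\sqrt2}$.

\subsection{The case of $M$-functions}
Galochkin \cite{Ga80} obtained $S$-numbers from Mahler equations of order one. Measures for full systems are due to Becker and Nishioka, who built on Nesterenko's elimination theory (see \cite[Chap.\ 4]{Ni96}). Becker conjectured that irrational automatic numbers are $S$-numbers, a statement contained in Corollary~\ref{coro}. Adamczewski and Bugeaud \cite{AB11} proved that they are not $U$-numbers, and this was extended to all $M$-values in \cite{AF25,AF26a}. The linear disjointness of the distinct rings $\M_{q,\alpha}$ is proved in \cite{AF26c}.

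The induction in Lemma~\ref{lem:mult} is the one of Nesterenko and Nishioka. Auxiliary polynomials with a matrix of extra variables occur in Mahler's method in \cite{AF23}. The idea of applying the Subspace Theorem to truncated expansions at the points $\alpha^{q^k}$, which underlies Lemma~\ref{lem:units} and Proposition~\ref{prop:Mall}, is due to Corvaja and Zannier \cite{CZ02}.

\subsection{The mixed case}
None of the works above considers polynomials involving both $E$-values and $M$-values. In view of Theorem~\ref{thm:general}, it is natural to expect that Theorem~\ref{thm:optimal} remains true with $\M$ in place of $\M_{q,\alpha}$. We do not prove this. Theorem~\ref{thm:separation} already holds in this generality, and the restriction comes from Proposition~\ref{prop:M}.

\end{document}
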